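# The sharp bilinear restriction estimate on $\mathbb R^{d-1}\times\mathbb T$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the best constant in the bilinear $L^q_tL^p_x$ estimate for frequency-separated Schrödinger waves on $\mathbb R^{d-1}\times\mathbb T$, for $1<p\le2$ and $1<q<p'$, at all frequencies and on all time intervals. For $d=2$ this removes the $R^{-\varepsilon}$ loss from a theorem of Deng, Di, Fan and Zhao, and includes the endpoint $p=5/3$. We deduce the unit-time $L^{2(d+2)/d}$ Strichartz estimate on $\mathbb R^{d-1}\times\mathbb T$, $d\ge3$, with no loss of derivatives. The proof uses no wave packets, and it also gives endpoint bilinear restriction estimates for general phases on $\mathbb R^d$.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $d\geq2$, and fix $C_0\ge4$. Call $f,g\in L^2(\mathbb R^{d-1}\times\mathbb T)$ *$R$-separated* if
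$$R/C_0\le|\xi-\eta|\le C_0R\qquad\text{for all }\xi\in\operatorname{supp}\hat f,\ \eta\in\operatorname{supp}\hat g .$$
This covers Fourier supports in two cubes of side $R$ at distance $\sim R$. Let $\mathbf B_{q,p}(R,T)$ be the best constant in
$$\|e^{it\Delta}f\;e^{it\Delta}g\|_{L^q_tL^p_x([0,T]\times\mathbb R^{d-1}\times\mathbb T)}\le \mathbf B_{q,p}(R,T)\,\|f\|_2\|g\|_2$$
over all $R$-separated pairs.

### Previous results

For $d=2$ and $5/3<p<2$, the main theorem of Deng, Di, Fan and Zhao [7] states that
$$\mathbf B_{p,p}(R,T_pR^{-\varepsilon})\lesssim_\varepsilon R^{2-4/p},\qquad T_p=R^{\frac{4p-8}{3-p}}. \tag{1}$$
At time $T_p$, and at $p=5/3$, their bound loses a factor $R^\varepsilon$. We know of no later improvement. We use no result from [7]. (Its arXiv version quotes a Euclidean wave packet bound with the factor $r^{(5-3p)/2p}$ for $p>5/3$, which fails for packets focusing at one point. Our proof independently establishes (1).)

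On $\mathbb R^d$, Tao [18], following Wolff [21], proved the bilinear estimate for $q=p>\frac{d+3}{d+1}$. Mixed norms and general phases were treated away from the endpoint in [5, 12, 13, 20]. Endpoint results are due to Tao [17] and Temur [19] for the cone, and to J. Lee [11] and Yang [22] for the elliptic paraboloid. For $d=2$, Yang leaves open the critical index $(q,p)=(4/3,2)$. He also lists the endpoints for hyperbolic paraboloids and for Klein–Gordon as further problems.

Takaoka and Tzvetkov [16] proved the lossless $L^4$ Strichartz estimate on $\mathbb R\times\mathbb T$; see also [2]. For $d\ge3$, the unit-time $L^{2(d+2)/d}$ estimate was known with a loss of $\varepsilon$ derivatives [1, 3]. Whether this loss can be removed on $\mathbb R^{d-1}\times\mathbb T$ is stated as open in [8]. Lossless estimates on tori over short, frequency-dependent intervals are proved in [14].

### New results

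**Theorem 1.** *Let $d\ge2$, $1<p\le2$ and $1<q<p'$. For all $R\ge1$ and $T>0$,*
$$\mathbf B_{q,p}(R,T)\asymp\sup_{0<\tau\le T}\tau^{1/q}\,\mathcal V(R,\tau)^{1/p'},\qquad \mathcal V(R,\tau)=\frac{R^d(1+R\tau)}{(1+R^2\tau)^{(d+1)/2}} .$$
*The implicit constants depend only on $d,p,q,C_0$.*

**Corollary 2.** *Let $d=2$ and $T\ge R^{-2}$. Then*
$$\mathbf B_{p,p}(R,T)\asymp\begin{cases}R^{2-4/p}+T^{\frac{3-p}{2p}},& 5/3\le p<2,\\[2pt] T^{\frac{3-p}{2p}}\big(1+\frac1{RT}\big)^{1/p'},&1<p<5/3.\end{cases}$$
*In particular, (1) holds with $\varepsilon=0$ for all $5/3\le p<2$. For these $p$, the bound $\mathbf B_{p,p}(R,T)\lesssim R^{2-4/p}$ holds if and only if $T\lesssim T_p$.*

**Theorem 3.** *Let $d\ge3$, $\mu>2$, $2<\nu\le4$ and $\frac2\mu+\frac d\nu=\frac d2$. Then*
$$\|e^{it\Delta}f\|_{L^\mu_tL^\nu_x([0,1]\times\mathbb R^{d-1}\times\mathbb T)}\lesssim\|f\|_{2}.$$

This includes $\mu=\nu=2(d+2)/d$, and for $d\ge4$ it includes every admissible pair with $2<\mu<\infty$.

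The upper bound in Theorem 1 is a case of a more general result. Let $0\le n\le d$ and $L\ge1$, and put
$$X=\mathbb R^{d-n}\times(\mathbb R/2\pi L\mathbb Z)^n,\qquad \Xi=\mathbb R^{d-n}\times(L^{-1}\mathbb Z)^n .$$
Equip $\Xi$ with the product of Lebesgue measure and $L^{-n}$ times counting measure. For real-valued $\phi_j\in C^\infty(\mathbb R^d)$ and $\chi_j\in C_c^\infty(\mathbb R^d)$, $j=1,2$, define
$$E_jf(t,x)=\int_\Xi e^{i(x\cdot\xi+t\phi_j(\xi))}\chi_j(\xi)f(\xi)\,d\xi .$$
Assume that whenever $\{j,k\}=\{1,2\}$, $\xi\in\operatorname{supp}\chi_j$ and $\eta,\eta'\in\operatorname{supp}\chi_k$,
$$\det\begin{pmatrix}0&(\nabla\phi_k(\eta')-\nabla\phi_j(\xi))^{\mathsf T}\\ \nabla\phi_k(\eta)-\nabla\phi_j(\xi)&D^2\phi_j(\xi)\end{pmatrix}\neq0. \tag{H}$$

**Theorem 4.** *Assume (H), $1<p\le2$ and $1<q<p'$. Then, uniformly in $L\ge1$ and $T>0$,*
$$\|E_1f\,E_2g\|_{L^q_tL^p_x([0,T]\times X)}\lesssim \sup_{0<r\le T}W(r)\;\|f\|_2\|g\|_2,\qquad W(r)=r^{1/q}\Big(\frac{(1+r/L)^n}{(1+r)^{(d+1)/2}}\Big)^{1/p'} .$$

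For $n=0$ this gives the global estimate on the line $\frac1q=\frac{d+1}{2p'}$, $q>1$, $1<p\le2$. That line contains $q=p=\frac{d+3}{d+1}$ and, when $d=2$, the critical index $(4/3,2)$. For invertible Hessians, (H) is a condition of the type used in [12, 20]. It holds for small separated caps on the paraboloid, the sphere and the Klein–Gordon hyperboloid.

We do not treat $q=1$, and we do not claim that Theorem 4 is sharp for $n\ge2$.

### Method and credit

We regard the dual function $F$ as an operator $M_F$ on $L^2$, as in work on orthonormal Strichartz estimates [9]. If $F$ and $G$ live at separated times, then $M_G^*M_F$ describes two successive collisions among three particles. Fixing their total momentum and energy leaves a generalized Radon transform. Its decay replaces the nonlocal $L^2$ estimate of Wolff and Tao. We then sum over time scales using the Cotlar–Stein lemma and the equal-mass splitting of Christ and Kiselev [6].

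Theorem 3 follows from a mass-adapted version of the broad–narrow argument of Bourgain and Guth [4], together with Maurey's random sampling argument.

### Standard tools

Besides the Littlewood–Paley inequality and the non-endpoint Euclidean Strichartz estimates, which are needed only in Section 5, we use two classical results.

**Hörmander's theorem** ([10]; [15, Ch. IX, §1]). Let $\Psi$ be smooth and real on $\mathbb R^N\times\mathbb R^N$, let $a\in C_c^\infty$, and suppose $|\det\partial_z\partial_w\Psi(z,w)|\ge c>0$ on $\operatorname{supp}a$. For $r\geq1$, the operator with kernel $e^{ir\Psi}a$ has norm at most $Cr^{-N/2}$ on $L^2(\mathbb R^N)$. The constant depends only on $c$, an open ball containing $\operatorname{supp}a$, and bounds for finitely many derivatives of $\Psi$ and $a$ on that ball.

**The Cotlar–Stein lemma** ([15, Ch. VII, §2]). If finitely many Hilbert space operators satisfy $\|Y_j^*Y_k\|,\|Y_jY_k^*\|\le\gamma(j-k)^2$, then $\|\sum_jY_j\|\le\sum_{l\in\mathbb Z}\gamma(l)$.

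## 2. The three-particle estimate

In Sections 2 and 3, constants depend only on $d,p,q,\phi_j,\chi_j$. A *test function* is a finite linear combination of indicators of bounded sets $I\times E\subset\mathbb R\times X$, with $I$ an interval and $E$ measurable. For a test function $F$, put
$$\tilde F(t,\zeta)=\int_XF(t,x)e^{ix\cdot\zeta}dx .$$
Let $M_F$ be the operator on $L^2(\Xi)$ with kernel
$$M_F(\xi,\eta)=\chi_1(\xi)\chi_2(\eta)\int\tilde F(t,\xi+\eta)\,e^{it(\phi_1(\xi)+\phi_2(\eta))}dt .$$
Then
$$\iint F\,E_1f\,E_2g\,dx\,dt=\int_\Xi f\cdot M_Fg\,d\xi . \tag{2}$$
By Plancherel's theorem, $\|E_1f(t)E_2g(t)\|_{L^1(X)}\lesssim\|f\|_2\|g\|_2$. Hence
$$\|M_F\|\lesssim\|F\|_{L^1_tL^\infty_x}. \tag{3}$$
Set
$$\kappa(r)=r(1+r)^{-(d+1)/2}(1+r/L)^n .$$

**Proposition 5.** *Let $I,J$ be intervals such that $r\le|t-s|\le4r$ for all $t\in I$, $s\in J$, where $r>0$. If $F,G$ are test functions supported in $I\times X$ and $J\times X$ respectively, then*
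$$\|M_G^*M_F\|+\|M_FM_G^*\|\lesssim\kappa(r)\,\|F\|_{L^2_{t,x}}\|G\|_{L^2_{t,x}} .$$

Fix $\psi\in C_c^\infty(\mathbb R)$ supported in $\{\frac12\le|\sigma|\le8\}$ and equal to $1$ on $\{1\le|\sigma|\le4\}$. For $P,\eta,\eta'\in\mathbb R^d$ and $\omega\in\mathbb R$, define
$$\Phi_P(\eta,\eta')=\phi_1(P-\eta-\eta')+\phi_2(\eta)+\phi_2(\eta'),$$
$$a_P(\eta,\eta')=\chi_1(P-\eta-\eta')^2\chi_2(\eta)\chi_2(\eta'),$$
$$K_{P,\omega}(\eta,\eta')=a_P(\eta,\eta')\int\psi(\tau/r)\,e^{i\tau(\Phi_P(\eta,\eta')-\omega)}d\tau .$$

**Lemma 6.** *The operator on $L^2(\Xi)$ with kernel $K_{P,\omega}$ has norm $\lesssim\kappa(r)$, uniformly in $P$ and $\omega$.*

*Proof.* We may assume that $P$ lies in a fixed bounded set, since otherwise $a_P=0$. Write $K=K_{P,\omega}$, $\Theta=\Phi_P-\omega$ and $\xi=P-\eta-\eta'$.

*Step 1: the estimate on $\mathbb R^d$.* Let $b(\sigma,\eta,\eta')$ be smooth and supported in $\operatorname{supp}\psi\times\operatorname{supp}a_P$, with each derivative bounded uniformly in the parameters. We claim that
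$$S_bh(\eta)=\int_{\mathbb R^d}\int_{\mathbb R}e^{ir\sigma\Theta(\eta,\eta')}b(\sigma,\eta,\eta')h(\eta')\,d\sigma\,d\eta'$$
satisfies
$$\|S_b\|_{L^2(\mathbb R^d)\to L^2(\mathbb R^d)}\lesssim(1+r)^{-(d+1)/2}. \tag{4}$$
This is trivial for $r\le1$, so let $r>1$. We have
$$\nabla_\eta\Theta=\nabla\phi_2(\eta)-\nabla\phi_1(\xi),\quad\nabla_{\eta'}\Theta=\nabla\phi_2(\eta')-\nabla\phi_1(\xi),\quad\partial_\eta\partial_{\eta'}\Theta=D^2\phi_1(\xi).$$
By (H) and compactness, there is $c>0$ such that
$$\mathcal D=\det\begin{pmatrix}\Theta&(\nabla_{\eta'}\Theta)^{\mathsf T}\\ \nabla_\eta\Theta&\partial_\eta\partial_{\eta'}\Theta\end{pmatrix}$$
satisfies $|\mathcal D|\ge c$ at all points of $\operatorname{supp}a_P$ where $|\Theta|\le c$.

Using a smooth cutoff in $\Theta$, split $b$ into a part supported where $|\Theta|\ge c/2$ and a part supported where $|\Theta|\le c$. For the first part, integration by parts in $\sigma$ shows that the kernel is $O(r^{-N})$ for every $N$. Its support is bounded, so (4) follows.

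Suppose now that $|\Theta|\le c$ on $\operatorname{supp}b$. We add a variable, as in [15, Ch. XI, §3]. Choose $\gamma\in C_c^\infty((1,2))$ with $\|\gamma\|_2=1$. Substituting $\sigma=yz$ gives
$$\gamma(y)S_bh(\eta)=\iint e^{ir\,yz\,\Theta(\eta,\eta')}\;y\gamma(y)\,b(yz,\eta,\eta')\;\big[\mathbf 1_{|z|\le8}\,h(\eta')\big]\,dz\,d\eta' .$$
The mixed Hessian of $yz\Theta$ in the variables $(y,\eta)$ and $(z,\eta')$ has determinant $(yz)^d\mathcal D$. This is bounded away from zero on the support of the amplitude. Also, $\omega$ is bounded unless $b=0$. Hörmander's theorem in dimension $d+1$ therefore gives (4), with a uniform constant.

The kernel $K$ is $r$ times the kernel of $S_b$ with $b=\psi(\sigma)a_P$. Each derivative in $\eta$ or $\eta'$ produces a factor $1+r$ times another kernel of this type. Thus, as operators on $L^2(\mathbb R^d)$,
$$\|\partial_\eta^\alpha\partial_{\eta'}^\beta K\|\lesssim_{\alpha,\beta}r\,(1+r)^{|\alpha|+|\beta|-(d+1)/2}. \tag{5}$$

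*Step 2: sampling.* Let $\delta=\min\{L^{-1},(1+r)^{-1}\}$. For $w\in C^1(\mathbb R)$,
$$w(k)=\frac1\delta\int_0^\delta\big[w(k+z)+(z-\delta)w'(k+z)\big]dz. \tag{6}$$
For $g\in L^2(\Xi)$ and $\alpha\in\{0,1\}^n$, define a function on $\mathbb R^d$ by
$$g_\alpha(\eta+(0,z))=(L\delta)^{-n}g(\eta)\prod_{i=1}^n(z_i-\delta)^{\alpha_i}\qquad(\eta\in\Xi,\ z\in[0,\delta)^n),$$
and $g_\alpha=0$ elsewhere. This is well defined because $\delta\le L^{-1}$, and
$$\|g_\alpha\|_{L^2(\mathbb R^d)}\le(L\delta)^{-n/2}\delta^{|\alpha|}\|g\|_{L^2(\Xi)} .$$
Applying (6) to $K$ in each of the $2n$ discrete variables gives
$$\iint_{\Xi\times\Xi}K\,g(\eta)h(\eta')=\sum_{\alpha,\beta\in\{0,1\}^n}\iint_{\mathbb R^d\times\mathbb R^d}\partial^\alpha_\eta\partial^\beta_{\eta'}K\;g_\alpha(\eta)h_\beta(\eta'),$$
where the derivatives act on the last $n$ coordinates. By (5) and $\delta(1+r)\le1$, the right side is
$$O\big((L\delta)^{-n}\,r(1+r)^{-(d+1)/2}\,\|g\|_2\|h\|_2\big).$$
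Finally, $(L\delta)^{-1}\le1+r/L$ because $L\ge1$. ∎

*Proof of Proposition 5.* Let $g,h\in L^2(\Xi)$. Expand $\langle M_Fg,M_Gh\rangle$, using the variables $(t,\eta)$ in $M_Fg(\xi)$ and $(s,\eta')$ in $M_Gh(\xi)$. The integral converges absolutely. Replace $\xi$ by the total momentum $P=\xi+\eta+\eta'\in\Xi$. The phase becomes
$$t\big(\phi_1(\xi)+\phi_2(\eta)\big)-s\big(\phi_1(\xi)+\phi_2(\eta')\big)=(t-s)\Phi_P(\eta,\eta')-t\phi_2(\eta')+s\phi_2(\eta).$$
We group $F$ with $h$, and $G$ with $g$:
$$U_P(t,\eta')=\tilde F(t,P-\eta')e^{-it\phi_2(\eta')}\overline{h(\eta')},\qquad V_P(s,\eta)=\tilde G(s,P-\eta)e^{-is\phi_2(\eta)}\overline{g(\eta)} .$$
Since $\psi((t-s)/r)=1$ on $I\times J$,
$$\langle M_Fg,M_Gh\rangle=\int\psi\Big(\frac{t-s}r\Big)e^{i(t-s)\Phi_P}\,a_P\;U_P(t,\eta')\,\overline{V_P(s,\eta)}\;dt\,ds\,d\eta\,d\eta'\,dP .$$
Put $\check U_P(\omega)=\int e^{it\omega}U_P(t,\cdot)\,dt$, and define $\check V_P$ likewise. Fourier inversion in $t-s$ gives
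$$\langle M_Fg,M_Gh\rangle=\frac1{2\pi}\int_\Xi\int_{\mathbb R}\big\langle K_{P,\omega}\check U_P(\omega),\check V_P(\omega)\big\rangle\,d\omega\,dP .$$
By Lemma 6, Cauchy–Schwarz and Plancherel in time, this is bounded by
$$C\kappa(r)\Big(\int_\Xi\|U_P\|_2^2\,dP\Big)^{1/2}\Big(\int_\Xi\|V_P\|_2^2\,dP\Big)^{1/2}.$$
Integrating first in $P$ shows that the two integrals equal $(2\pi)^d\|F\|_2^2\|h\|_2^2$ and $(2\pi)^d\|G\|_2^2\|g\|_2^2$. This proves the bound for $M_G^*M_F$.

The transpose of $M_F$ is the same operator with the indices $1,2$ exchanged, and (H) is symmetric in these indices. Hence the same bound holds for $M_FM_G^*$. ∎

## 3. Proof of Theorem 4

Write $\|F\|_*=\|F\|_{L^{q'}_tL^{p'}_x}$ and
$$\theta=\frac1q-\frac1{p'}=\frac1p-\frac1{q'}>0 .$$
Note that $W(r)=r^\theta\kappa(r)^{1/p'}$.

**Lemma 7.** *In the setting of Proposition 5,*
$$\|M_G^*M_F\|+\|M_FM_G^*\|\lesssim W(r)^2\Big(\frac{|I||J|}{r^2}\Big)^\theta\|F\|_*\|G\|_* .$$

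*Proof.* Normalize $F$ and $G$ in $L^p_tL^{p'}_x$. Let $m(t)=\|F(t)\|_{p'}$, and on the set where $F\ne0$ put
$$F_z=\frac F{|F|}\Big(\frac{|F|}{m}\Big)^{p'z/2}m^{p(1-z/2)} .$$
Set $F_z=0$ elsewhere. Then $F_z$ is a test function and $F_{2/p'}=F$. It has norm $1$ in $L^1_tL^\infty_x$ when $\operatorname{Re}z=0$, and norm $1$ in $L^2_{t,x}$ when $\operatorname{Re}z=1$. Define $G_z$ likewise.

Apply the three lines theorem to $M_{G_{\bar z}}^*M_{F_z}$ and $M_{F_z}M_{G_{\bar z}}^*$, using (3) and Proposition 5. Undoing the normalization, we get
$$\|M_G^*M_F\|+\|M_FM_G^*\|\lesssim\kappa(r)^{2/p'}\|F\|_{L^p_tL^{p'}_x}\|G\|_{L^p_tL^{p'}_x}.$$
Hölder's inequality in time finishes the proof. ∎

We also need the following inequality for Hilbert space operators:
$$\|S+S'\|^2\le\max(\|S\|^2,\|S'\|^2)+2\|S^*S'\|+\|SS'^*\| . \tag{7}$$
To prove it, note that $\|S+S'\|^2\le\|S^*S+S'^*S'\|+2\|S^*S'\|$. The identity $\|C^*C\|=\|CC^*\|$ for the column operator $C=\binom S{S'}$ gives
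$$\|S^*S+S'^*S'\|=\left\|\begin{pmatrix}SS^*&SS'^*\\S'S^*&S'S'^*\end{pmatrix}\right\| .$$
Splitting this matrix into its diagonal and off-diagonal parts yields (7).

Now let $W_T=\sup_{0<r\le T}W(r)$. Let $A$ be the supremum of $\|M_F\|$ over test functions supported in $[0,T]\times X$ with $\|F\|_*\le1$. By (2) and duality, $A$ is the best constant in the bilinear estimate on $[0,T]$. It is finite, because $E_j$ maps $L^2(\Xi)$ boundedly into $L^\infty_t(L^2_x\cap L^\infty_x)$. We must show that $A\lesssim W_T$, so we may assume $A\ge W_T$.

Fix such an $F$. Since $q'<\infty$, there is $t_0\in[0,T]$ such that both $F\mathbf 1_{t<t_0}$ and $F\mathbf 1_{t>t_0}$ have norm $\|\cdot\|_*$ at most $2^{-1/q'}$. Let $S$ and $S'$ be the corresponding operators. Then
$$M_F=S+S',\qquad\|S\|,\|S'\|\le2^{-1/q'}A. \tag{8}$$

For $j\ge0$, let $S_j$ and $S_j'$ be the parts of $S$ and $S'$ that come from the times
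$$2^{-j-1}T<|t-t_0|\le2^{-j}T .$$
For $j<0$, set them equal to zero. Each has norm at most $A$. By (3), the series $S=\sum S_j$ and $S'=\sum S'_j$ converge absolutely.

For pieces on opposite sides of $t_0$, Lemma 7 applies with $r=2^{-\min(j,k)-1}T$. It gives
$$\|S_j^*S_k'\|+\|S_jS_k'^*\|\lesssim W_T^2\,2^{-\theta|j-k|}. \tag{9}$$
For pieces on the same side with $|j-k|\ge2$, it applies with $r=2^{-\min(j,k)-2}T$. Using the trivial bound $A^2$ when $|j-k|\le1$, we obtain
$$\|S_j^*S_k\|+\|S_jS_k^*\|+\|S_j'^*S_k'\|+\|S_j'S_k'^*\|\lesssim A^2\,2^{-\theta|j-k|}. \tag{10}$$

Fix $l\in\mathbb Z$ and put $Y_j=S_j^*S'_{j+l}$. By (9), $\|Y_j\|\lesssim W_T^22^{-\theta|l|}$. Moreover,
$$Y_j^*Y_k=S_{j+l}'^*\,(S_jS_k^*)\,S'_{k+l},\qquad Y_jY_k^*=S_j^*\,(S'_{j+l}S_{k+l}'^*)\,S_k .$$
By (10), both products have norm $\lesssim A^42^{-\theta|j-k|}$. They also have norm $\lesssim W_T^42^{-2\theta|l|}$. Taking the geometric mean of these bounds,
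$$\|Y_j^*Y_k\|+\|Y_jY_k^*\|\lesssim A^2W_T^2\,2^{-\theta|l|}\,2^{-\theta|j-k|/2}.$$
The Cotlar–Stein lemma gives $\|\sum_jY_j\|\lesssim AW_T2^{-\theta|l|/2}$. Summing over $l$, we find $\|S^*S'\|\lesssim AW_T$.

The bounds (9) and (10) are unchanged when all the operators are replaced by their adjoints. So also $\|SS'^*\|\lesssim AW_T$.

Insert these two estimates and (8) into (7), and take the supremum over $F$:
$$A^2\le2^{-2/q'}A^2+CAW_T .$$
Since $A$ is finite and $2^{-2/q'}<1$, it follows that $A\lesssim W_T$. ∎

## 4. Proofs of Theorem 1 and Corollary 2

**Upper bound.** Let $f,g$ be nonzero and $R$-separated. A common Galilean transformation, with frequency in $\mathbb R^{d-1}\times\mathbb Z$, preserves all the norms involved. We may therefore assume that both Fourier supports lie in $\{|\xi|\le2C_0R\}$.

Replace each wave $u$ by $u(R^{-2}t,R^{-1}x)$. We are then in the setting of Theorem 4 with $n=1$, $L=R$ and $\phi_1=\phi_2=-|\xi|^2$, on the time interval $[0,R^2T]$. The Fourier supports lie in $\{|\xi|\le2C_0\}$, at distance at least $1/C_0$ from each other.

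Decompose both waves using a fixed finite grid of frequency cubes of diameter $1/(100C_0)$. For each pair of cubes that occurs, take fixed cutoffs $\chi_1,\chi_2$ equal to $1$ on the cubes and supported in their doubles. The determinant in (H) is a nonzero constant times $(\eta-\xi)\cdot(\eta'-\xi)$, and this inner product is positive on the supports. So Theorem 4 applies to each pair. Summing and undoing the scaling,
$$\mathbf B_{q,p}(R,T)\lesssim R^{d/p'-2/q}\sup_{0<\tau\le T}W(R^2\tau)=\sup_{0<\tau\le T}\tau^{1/q}\,\mathcal V(R,\tau)^{1/p'} .$$

**Lower bound.** We use Knapp examples, as in [7, Appendix B]. Write $\xi=(\xi',\xi_d)$ and $x=(x',x_d)$. Fix $0<\tau\le T$, and put
$$\rho=\min(R,\tau^{-1/2}),\qquad\ell=\min(R,(R\tau)^{-1}),\qquad N=\lceil2R\rceil,$$
$$\Omega=\{\xi\in\mathbb R^{d-1}\times\mathbb Z:\ |\xi'|\le\rho/10,\ |\xi_d|\le\ell/10\}.$$
Then $|\Omega|\asymp\rho^{d-1}(1+\ell)\asymp\mathcal V(R,\tau)$. The functions defined by $\hat f=\mathbf 1_\Omega$ and $\hat g=\mathbf 1_{\Omega+Ne_d}$ are $R$-separated.

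Suppose that $0\le t\le\tau$, $|x'|\le1/\rho$ and $|x_d|\le1/(1+\ell)$. For $\xi\in\Omega$,
$$|x\cdot\xi|+t|\xi|^2+2tN|\xi_d|\le0.2+0.02+0.6<1 .$$
Hence $|e^{it\Delta}f|,|e^{it\Delta}g|\gtrsim|\Omega|$ on this region, whose spatial measure is $\asymp|\Omega|^{-1}$. Since $\|f\|_2\|g\|_2\asymp|\Omega|$, we get $\mathbf B_{q,p}(R,T)\gtrsim\tau^{1/q}|\Omega|^{1/p'}$. This proves Theorem 1. ∎

For $d=2$ and $q=p\in(1,2)$,
$$\tau^{1/p}\mathcal V(R,\tau)^{1/p'}\asymp\begin{cases}\tau^{1/p}R^{2/p'},&\tau\le R^{-2},\\ \tau^{\frac{5-3p}{2p}}R^{-1/p'},&R^{-2}\le\tau\le R^{-1},\\ \tau^{\frac{3-p}{2p}},&\tau\ge R^{-1}.\end{cases}$$
Taking the supremum over $\tau\le T$ gives Corollary 2. ∎

## 5. Proof of Theorem 3

A *wave* is a function $u=e^{it\Delta}f$ on $[0,1]\times\mathbb R^{d-1}\times\mathbb T$. Its *spectrum* is $\operatorname{supp}\hat f$, and we write $\|u\|=\|f\|_2$. For a set $B$ of frequencies, $u_B$ denotes the Fourier projection of $u$ to $B$.

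Put $q=\mu/2$, $p=\nu/2$ and $s=\min(\mu,\nu)>2$. Let $\mathsf S=L^\mu_tL^\nu_x$ and $\mathsf Z=L^q_tL^p_x$. The triangle inequality in $L^{\mu/s}_tL^{\nu/s}_x$ gives
$$\big\|\max_j|u_j|\big\|_{\mathsf S}\le\Big(\sum_j\|u_j\|_{\mathsf S}^s\Big)^{1/s}. \tag{11}$$

We have $1/q=d/(2p')$. Since $d\ge3$ and $\mu>2$, it follows that $1<q<p'$. For $\tau\le1$,
$$\tau^{d/2}\mathcal V(R,\tau)\le\frac{1+R\tau^{1/2}}{(1+R^2\tau)^{1/2}}\le\sqrt2 .$$
Theorem 1 therefore gives, uniformly in $R\ge1$,
$$\|uv\|_{\mathsf Z}\lesssim\|u\|\|v\|\qquad\text{for $R$-separated waves }u,v. \tag{12}$$

The estimate $\|u\|_{\mathsf S}\lesssim\|u\|$ is immediate in two cases:

* **(a)** The spectrum lies in the unit ball. Use Bernstein's inequality.
* **(b)** The spectrum lies in one hyperplane $\xi_d=k$. Use the Strichartz estimate on $\mathbb R^{d-1}$ for the pair $(\mu_1,\nu)$ with $\frac2{\mu_1}+\frac{d-1}\nu=\frac{d-1}2$. Here $\mu_1>\mu>2$, so Hölder's inequality in time applies.

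Fix $N\geq1$, and consider only waves whose spectrum lies in some cube of side $N$. This class is preserved by Fourier multipliers and Galilean transformations. Let $A$ now denote the best constant in $\|u\|_{\mathsf S}\le A\|u\|$ on this class. It is finite by Bernstein's inequality. By density, it suffices to bound $A$ independently of $N$. No constant below depends on $N$.

Let $D_0=\{|\xi|\le1\}$, and let $D_k=\{2^{k-1}<|\xi|\le2^k\}$ for $k\ge1$.

**Lemma 8.** *For every $\varepsilon>0$ there are $\delta>0$ and $C_\varepsilon$ with the following property. If $\|w\|\le1$ and $\|w_{D_k}\|^2\le\delta$ for all $k$, then $\|w\|_{\mathsf S}\le\varepsilon A+C_\varepsilon$.*

*Proof.* Let $w=\sum_{k\ge0}w_k$ be a smooth Littlewood–Paley decomposition, whose $k$th multiplier is nonnegative and vanishes outside $D_k\cup D_{k+1}$. The sum is finite. The numbers $c_k=\|w_k\|^2$ satisfy $c_k\le2\delta$ and $\sum c_k\le1$. The Littlewood–Paley inequality in $L^\nu_x$ gives
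$$\|w\|_{\mathsf S}^2\lesssim\Big\|\sum_k|w_k|^2\Big\|_{\mathsf Z}.$$

Let $h$ be the random function equal to $|w_k|/\|w_k\|$ with probability $c_k$, and equal to zero with the remaining probability. Let $h_1,\dots,h_J$ be independent copies of $h$, where $J\geq2$. Then, pointwise,
$$\sum_k|w_k|^2=\frac1J\,\mathbb E\sum_ih_i^2,\qquad\sum_ih_i^2\le\max_ih_i^2+\sum_{i\ne j}h_ih_j .$$
By (11), $\|\max_ih_i^2\|_{\mathsf Z}\le J^{2/s}A^2$.

If $|k-l|\ge3$, then $w_k$ and $w_l$ are $2^{\max(k,l)}$-separated, so (12) applies. The probability that $h_1,h_2$ come from indices with $|k-l|\le2$ is at most $10\delta$. Hence $\mathbb E\|h_1h_2\|_{\mathsf Z}\le C+10\delta A^2$. Altogether,
$$\|w\|_{\mathsf S}^2\lesssim J^{2/s-1}A^2+J+J\delta A^2 .$$
Since $s>2$, we conclude by choosing $J$ large and then $\delta$ small. ∎

Call two waves $u,v$ *opposite* if there is $\xi_0\in\mathbb R^{d-1}\times\mathbb Z$ such that $(\xi-\xi_0)\cdot(\eta-\xi_0)\le0$ for all $\xi$ in the spectrum of $u$ and all $\eta$ in the spectrum of $v$.

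**Lemma 9.** *If $u,v$ are opposite and $\|u\|,\|v\|\le1$, then for every $\varepsilon>0$,*
$$\|uv\|_{\mathsf Z}\le2\varepsilon A^2+C_\varepsilon(1+A).$$

*Proof.* By Galilean invariance we may take $\xi_0=0$. Then $|\xi-\eta|\ge\max(|\xi|,|\eta|)$ on the spectra.

Take $\delta$ from Lemma 8. Let $u^\sharp$ be the sum of those $u_{D_k}$ with $\|u_{D_k}\|^2>\delta$; there are at most $1/\delta$ of them. Put $u^\flat=u-u^\sharp$, and split $v$ in the same way. Then
$$uv=u^\sharp v^\sharp+u^\flat v+u^\sharp v^\flat .$$
By Hölder's inequality and Lemma 8, each of the last two terms has $\mathsf Z$ norm at most $A(\varepsilon A+C_\varepsilon)$.

The first term is a sum of at most $\delta^{-2}$ products $u_{D_k}v_{D_l}$. If $k=l=0$, we use (a). Otherwise the two factors are $2^{\max(k,l)}$-separated, and we use (12). Thus $\|u^\sharp v^\sharp\|_{\mathsf Z}\lesssim\delta^{-2}$. ∎

*Conclusion of the proof.* Let $\|u\|=1$ and $0<\lambda<1$. For each $i=1,\dots,d$, cut the $i$th frequency axis at the quantiles of the probability measure $I\mapsto\|u_{\{\xi_i\in I\}}\|^2$. This partitions the axis into $O(1/\lambda)$ intervals. Each has mass at most $\lambda$, except that for $i=d$ an interval may instead be a single integer.

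For nonempty $\Sigma\subset\{1,\dots,d\}$, let $\mathcal P_\Sigma$ be the partition of frequency space obtained by prescribing one interval in each coordinate $i\in\Sigma$. Every $B\in\mathcal P_\Sigma$ either satisfies $\|u_B\|^2\le\lambda$ or lies in a hyperplane $\xi_d=k$. Since $\sum_{B\in\mathcal P_\Sigma}\|u_B\|^2=1$, (11) and (b) give
$$\Big\|\max_{B\in\mathcal P_\Sigma}|u_B|\Big\|_{\mathsf S}\le\lambda^{1/2-1/s}A+C. \tag{13}$$

Call the members of $\mathcal P_{\{1,\dots,d\}}$ *boxes*. Write $B\perp B'$ if two boxes use different intervals in every coordinate. In that case $u_B$ and $u_{B'}$ are opposite: choose each coordinate of $\xi_0$ weakly between the two intervals, taking an integer in the last coordinate.

At a given point $(t,x)$, let $B^*=\prod_iI_i^*$ be a box that maximizes $|u_B(t,x)|$. By inclusion–exclusion,
$$1=\sum_{\Sigma\ne\emptyset}(-1)^{|\Sigma|+1}\prod_{i\in\Sigma}\mathbf 1_{I_i^*}(\xi_i)+\sum_{B\perp B^*}\mathbf 1_B(\xi).$$
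At that point we also have $|u_B|\le|u_Bu_{B^*}|^{1/2}$ for every box $B$. Consequently, everywhere,
$$|u|\le\sum_{\Sigma\ne\emptyset}\max_{B\in\mathcal P_\Sigma}|u_B|+\sum_{B\perp B'}|u_Bu_{B'}|^{1/2}.$$

Take $\mathsf S$ norms, apply (13) and Lemma 9, and take the supremum over $u$:
$$A\le2^d\big(\lambda^{1/2-1/s}A+C\big)+C\lambda^{-2d}\big(2\varepsilon A^2+C_\varepsilon(1+A)\big)^{1/2}.$$
Choosing first $\lambda$ and then $\varepsilon$ small gives $A\le\frac12A+C(1+A)^{1/2}$. Hence $A\lesssim1$, uniformly in $N$. ∎
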